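\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\poly}{poly}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sum}{\mathcal{S}}
\newcommand{\eqdef}{\mathbin{\stackrel{\rm def}{=}}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\A}{\bv{A}}
\newcommand{\B}{\bv{B}}
\newcommand{\I}{\bv{I}}
\newcommand{\M}{\bv{M}}
\newcommand{\Sig}{\bv{\Sigma}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

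\title{Spectrum Approximation in Input-Sparsity Time:\\ Algorithms and Barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the singular value spectrum of a matrix $\A$ can be summarized in about the time it takes to read its $\nnz(\A)$ nonzero entries. In $\tilde O(\nnz(\A)\epsilon^{-3})$ time we compute a list of approximate singular values that determines \emph{every unitarily invariant norm} of $\A$ to relative error $\epsilon$. For each fixed $p>1/2$ we approximate the Schatten $p$-norm in $\tilde O(\nnz(\A)\epsilon^{-1/p}+\poly(1/\epsilon))$ time. For the nuclear norm of an $n\times n$ matrix and constant $\epsilon$, the best previous bounds were $\tilde O(\nnz(\A)n^{1/3}+n\sqrt{\nnz(\A)})$ for uniformly sparse rows (Musco, Netrapalli, Sidford, Ubaru and Woodruff) and $\tilde O(n^2)$ (Derezi\'nski and Sidford). We assume nothing about $\A$ and do not use fast matrix multiplication.

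The algorithms rest on two facts. Ridge regression takes nearly linear time on matrices that are \emph{flat}, meaning that no row or column carries too much of the Schatten norm. And any matrix can be made flat, in nearly linear time, by shrinking so few rows and columns that its spectral histogram barely changes.

For $p\le 1/2$ our runtimes grow by a factor $s^{1/p-2+\eta}$, where $s$ is at most the row sparsity and $\eta>0$ is arbitrary. We show that removing this factor from our solver for any $p<1/2$, or lowering the exponent of $\epsilon^{-1/p}$ when $p$ is not an even integer, would beat Krylov methods on general matrices.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\A\in\R^{n\times d}$ have singular values $\sigma_1\ge\sigma_2\ge\cdots$ and $m=\nnz(\A)$ nonzero entries. Many statistics of $\A$ depend only on its singular values. Examples are the spectral sums
\[
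\Sum_f(\A)\eqdef\sum_i f(\sigma_i),
\]
which for $f(x)=x^p$ give the Schatten norms $\norm{\A}_p^p$, and the unitarily invariant norms, which include the nuclear norm $\norm{\A}_1$ and the Ky Fan norms $\sigma_1+\dots+\sigma_k$.

Musco, Netrapalli, Sidford, Ubaru and Woodruff \cite{MNSUW18} showed that such statistics can be approximated without a full SVD. They estimated the nuclear norm of an $n\times n$ matrix in $\tilde O(n^{2.18}\epsilon^{-3})$ time, or in $\tilde O((mn^{1/3}+n\sqrt m)\epsilon^{-3})$ time if its rows are uniformly sparse. The dense bound was lowered to $\tilde O(n^{2.11}\poly(1/\epsilon))$ in \cite{DMY25}. Derezi\'nski and Sidford \cite{DS26} then obtained $\tilde O((m+d^2)\poly(1/\epsilon))$, which is nearly optimal for dense inputs. For sparse inputs a polynomial gap remained: with $O(1)$ entries per row, the best of these bounds is $n^{3/2}$, while the input has size $O(n)$. We close this gap for all unitarily invariant norms at once.

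\subsection{Our Contributions}

\paragraph{Upper Bounds:}
Let $d_s(\A)$ be the largest number of nonzeros in a row of $\A$. Fix constants $p>0$ and $\eta\in(0,1)$, and set
\begin{equation}\label{eq:gamma}
s\eqdef\min\{d_s(\A),\sqrt m\},\qquad
\Gamma_p\eqdef\begin{cases}1&\text{if }p>1/2,\\ s^{1/p-2+\eta}&\text{if }p\le 1/2.\end{cases}
\end{equation}
Our main result approximates the whole spectrum.

\begin{theorem}[Spectrum Approximation]\label{thm:main}
Fix $p\in(0,1]$. Given $\A\in\R^{n\times d}$ and $\epsilon\in(0,1/2)$, one can compute in $\tilde O(m\Gamma_p\,\epsilon^{-2-1/p})$ time a list $\tilde\sigma_1\ge\tilde\sigma_2\ge\dots\ge0$ (with trailing zeros omitted) such that, with high probability,
\[
\tilde\sigma_k\le\sigma_k\qquad\text{and}\qquad\sum_{i=1}^k\tilde\sigma_i^p\ge(1-\epsilon)\sum_{i=1}^k\sigma_i^p\qquad\text{for all }k.
\]
For $p=1$ the runtime is $\tilde O(m/\epsilon^3)$, and the list gives a $(1\pm\epsilon)$ approximation to every unitarily invariant norm of $\A$.
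\end{theorem}

For a single Schatten norm the dependence on $\epsilon$ can be made much smaller.

\begin{theorem}[Schatten $p$-Norms]\label{thm:schatten}
Fix $p>0$. Given $\A\in\R^{n\times d}$ and $\epsilon\in(0,1/2)$, one can compute $X\in(1\pm\epsilon)\norm{\A}_p^p$ with high probability in time
\[
\tilde O\left(m\Gamma_p\,\epsilon^{-1/p}+\poly(1/\epsilon)\right)\qquad\text{or}\qquad\tilde O\left(m\Gamma_p\,\epsilon^{-\max\{2,\,1+1/p\}}\right).
\]
\end{theorem}

Table \ref{tab:results} compares these bounds with earlier ones. For $p>1/2$ the dependence on $m$ is optimal up to logarithmic factors, since one unread entry can dominate the norm. If the rows of $\A$ have polylogarithmically many nonzeros, as for the incidence matrix of any weighted graph, the runtime is nearly linear for \emph{every} fixed $p>0$. The dependence on $\epsilon$ in \cite{MNSUW18} is $\epsilon^{-\max\{3,1+1/p\}}$ for Schatten norms and $\epsilon^{-7}$ for Ky Fan norms.

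\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|}
\hline
\textbf{Norm}&\textbf{Earlier runtimes}&\textbf{This paper}\\\hline
Nuclear&$mn^{1/3}+n\sqrt m$ $(*)$,\quad $n^2$ $(\dagger)$&$m$\\\hline
Ky Fan $k$&$m\sqrt k+nk$&$m$\\\hline
Schatten, $p>2$&$\sqrt{mn\,d_s(\A)}$,\quad $mn^{\frac1{1+p}}+n^{1+\frac2{1+p}}$&$m$\\\hline
Schatten, $1/2<p<2$&$mn^{\frac{2-p}{2+p}}+\sqrt m\,n^{\frac{4-p}{2+p}}$ $(*)$,\quad $n^2$ $(\dagger)$&$m$\\\hline
Schatten, $p\le1/2$&$mn^{\frac{2-p}{2+p}}+\sqrt m\,n^{\frac{4-p}{2+p}}$ $(*)$&$m\,s^{1/p-2+\eta}$\\\hline
\end{tabular}
\caption{Runtimes for $n\times n$ matrices and constant $\epsilon$, without logarithmic factors. Bounds marked $(\dagger)$ are from \cite{DS26}, and the other earlier bounds are from \cite{MNSUW18}. Those marked $(*)$ assume $d_s(\A)=O(m/n)$. For $p<1/2$, \cite{DS26} also gives superquadratic bounds using fast matrix multiplication, which remain better than ours on dense matrices.}
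\label{tab:results}
\end{table}

\paragraph{Barriers:}
One would like nearly linear time for all $p>0$ and all matrices. We do not achieve this, and for $p<1/2$ it is open even for dense matrices. We do show that $1/2$ is the limit of our approach, short of progress on general linear systems. If our solver ran in almost linear time for some $p<1/2$, then every system of condition number $\kappa$ could be solved in $(m\kappa^{2p})^{1+o(1)}$ time, whereas conjugate gradient on the normal equations takes $\tilde O(m\kappa)$. Likewise, lowering the exponent $1/p$ in Theorem \ref{thm:schatten}, for $p$ not an even integer, would beat Krylov methods for a basic numerical rank problem. These statements are reductions and not unconditional lower bounds.

\subsection{Related Work on Spectral Sums}\label{sec:prior}

The reduction from spectral histograms to ridge regression is from \cite{MNSUW18}, which builds on the step function approximations of \cite{FMMS16,AL17} and also surveys applications. That paper and \cite{DMY25,DS26} all solve regression problems in $\A$ itself to high accuracy. We solve them only in a reweighted matrix. As a result our histogram (Theorem \ref{thm:hist}) has an additive error that the histogram of \cite{MNSUW18} does not have. In exchange, its runtime involves no condition number. Progress on the matrix multiplication exponent, such as the recent bound $\omega\le9/4$ \cite{OAI26}, does not remove the terms $mn^{1/3}$ or $d^2$ from the earlier runtimes.

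The closest work to our solver is \cite{DS26}. It uses recursive preconditioning \cite{ST14} with growing regularization, and it alternates between a system and its dual through the Woodbury identity. We take this structure from \cite{DS26}, where the threshold $p=1/2$ also appears. The matrices in that recursion are sketches, which have smaller dimensions than the input but need not have fewer nonzeros. Ours are random submatrices.

Cohen et al.\ \cite{CLMMPS15} showed that reweighting a few rows makes all leverage scores of a matrix small. Our flattening theorem is a two-sided, multiscale analogue that runs in nearly linear time. Its doubling schedule resembles those of \cite{LMP13,KLMMS14}, and it estimates scores by random projection as in \cite{SS11}. Random submatrices have been analyzed through square root factors in work on sublinear time algorithms \cite{MW17,BDDMR23}. For symmetric $\A$, \cite{BJMMR25} approximates the eigenvalues to total error $\epsilon\norm{\A}_1$ with $\tilde O(\sqrt n/\epsilon)$ matrix-vector products. Theorem \ref{thm:main} gives this error for singular values in $\tilde O(m/\epsilon^3)$ time.

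\subsection{Algorithmic Approach}\label{sec:approach}

\paragraph{Spectral Sums via Ridge Regression:}
The matrix $\A^\top\A(\A^\top\A+\lambda^2\I)^{-1}$ has an eigenvalue above $1/2$ for each $\sigma_i>\lambda$. We can count these by estimating the trace of a low degree polynomial in it. The difficulty is the linear system, on which Krylov methods spend about $\sigma_1/\lambda$ iterations. For the nuclear norm this ratio can be $n$ or more.

\paragraph{Sampling Both Rows and Columns:}
Call $\B$ \emph{flat} if the diagonal entries of $(\B\B^\top)^{p/2}$ and $(\B^\top\B)^{p/2}$ are at most $1$. A flat matrix may have very large singular values, but their singular vectors must be spread out. At regularization $\lambda^2$ it then suffices to keep each row and each column with probability about $\lambda^{-p}$. An entry survives with probability about $\lambda^{-2p}$, whatever the sparsity pattern is. A recursive solver for $\B^\top\B+\I$ visits level $\lambda$ about $\lambda$ times, so it spends about $m\lambda^{1-2p}$ time there. For $p>1/2$ the total is $\tilde O(m)$.

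\paragraph{Flattening in Place of Deflation:}
Earlier algorithms treat the large singular values by deflation or sketching. We use the freedom that counting gives: changing $b$ rows and columns of $\A$ changes the number of singular values above any threshold by at most $b$. So we may shrink the rows and columns that violate flatness. Finding them requires a solver, and the solver requires flatness. To break this circle we start from a tiny multiple of $\A$, which is flat. We repeatedly halve its heavy rows, halve its heavy columns, and double the whole matrix. A monotonicity argument shows that flatness is never lost.

\paragraph{From Histograms to Norms:}
At threshold $\lambda$ we allow ourselves to alter $\epsilon\sum_{\sigma_i>\lambda}(\sigma_i/\lambda)^p$ rows and columns. This count does not involve the singular values below $\lambda$, which is why all Ky Fan norms can be handled together. Over all thresholds, the errors add up to an $\tilde O(\epsilon)$ fraction of each sum $\sigma_1^p+\dots+\sigma_k^p$.

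\subsection{Paper Outline}

\noindent\textbf{Section \ref{sec:prelim}: Preliminaries}. We fix notation and state the standard tools that we use.

\medskip\noindent\textbf{Section \ref{sec:solver}: Ridge Regression}. We give the solver for flat matrices.

\medskip\noindent\textbf{Section \ref{sec:flatten}: Flattening}. We reduce arbitrary matrices to flat ones.

\medskip\noindent\textbf{Section \ref{sec:hist}: Spectrum Approximation}. We compute histograms and prove Theorem \ref{thm:main}.

\medskip\noindent\textbf{Section \ref{sec:lower}: Barriers}. We relate further improvements to problems on general matrices.

\medskip\noindent\textbf{Section \ref{sec:schatten}: Improved Error Dependence}. We prove Theorem \ref{thm:schatten}.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Matrix Properties:}
The input $\A\ne\bv0$ is a list of its nonzero entries. We discard zero rows and columns, so $n,d\le m$. We write $\norm{\cdot}$ for the spectral and Euclidean norms, and we pad lists of singular values with zeros. A matrix $\B\in\R^{n\times d}$ is \emph{supported on} $\A$ if $\B_{ij}=0$ whenever $\A_{ij}=0$. A symmetric matrix $\bv Z$ is a \emph{$\delta$-inverse} of $\M\succ0$ if $(1-\delta)\M^{-1}\preceq\bv Z\preceq(1+\delta)\M^{-1}$. We set
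\[
\rho(x)\eqdef\frac{x^2}{1+x^2},\qquad N(\lambda)\eqdef|\{i:\sigma_i(\A)>\lambda\}|,\qquad E_p(\B,\lambda)\eqdef\sum_{i:\,\sigma_i(\B)>\lambda}\left(\frac{\sigma_i(\B)}{\lambda}\right)^p.
\]
The quantity $E_p(\B,\lambda)$ is nondecreasing in each singular value, and
\begin{equation}\label{eq:Ep}
N(\lambda)\le E_p(\A,\lambda),\qquad E_p(\B,K\lambda)\le K^{-p}E_p(\B,\lambda)\quad\text{for }K\ge1.
\end{equation}

\medskip\noindent\textbf{Model and Asymptotic Notation:}
We count exact operations on real numbers, with elementary functions and random samples at unit cost. Let $L\eqdef\log_2(2m/\epsilon)$. Subroutines that are run at lower accuracy use the same $L$. The notation $\tilde O(\cdot)$ hides powers of $L$. Hidden constants and exponents, including those in $\poly(\cdot)$, may depend on $p$ and $\eta$. `With high probability' (w.h.p.) means with probability $1-2^{-cL}$, where the constant $c$ can be made as large as we like. Our algorithms make $2^{O(L)}$ calls to randomized subroutines, each with fresh randomness, and we take union bounds over these calls without comment.

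\medskip\noindent\textbf{Standard Tools:}
The first fact is the matrix Bernstein inequality \cite[Theorem 1.4]{Tro12}, applied to terms of norm at most $\theta/q$ and total variance at most $2\theta/q$.

\begin{fact}[Sampling]\label{fact:sample}
Let $\bv z_i$ be vectors of dimension at most $m$ with $\norm{\sum_i\bv z_i\bv z_i^\top}\le2$, and let $L\theta\le q\le1$. Let $\chi_i$ be independent random variables. Suppose that for each $i$, either $\chi_i=1$ always, or $\norm{\bv z_i}^2\le\theta$ and $\chi_i$ is $1/q$ with probability $q$ and $0$ otherwise. Then w.h.p.\ $\norm{\sum_i(\chi_i-1)\bv z_i\bv z_i^\top}\le C_0\sqrt{L\theta/q}$, where $C_0\ge1$ is a constant.
\end{fact}

\begin{fact}[Preconditioned Chebyshev Iteration \cite{GV61,ST14}]\label{fact:cheb}
Let $\M\succ0$, and let $\bv Z$ be symmetric with $a\M^{-1}\preceq\bv Z\preceq b\M^{-1}$ for known $0<a\le b$. For $0<\delta\le1/2$, a fixed $\delta$-inverse of $\M$ can be applied to any vector using $O(\sqrt{b/a}\log(1/\delta))$ products with $\M$, products with $\bv Z$, and vector operations.
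\end{fact}

\begin{fact}[Trace Estimation]\label{fact:trace}
Let $\bv Q\succeq0$, $\xi\in(0,1]$ and $w>0$. Let $\bv g_1,\dots,\bv g_R$ be independent standard Gaussian vectors, with $R\ge\max\{1,CL\norm{\bv Q}/(\xi^2w)\}$ for a large constant $C$. Then w.h.p.
\[
\Big|\frac1R\sum_j\bv g_j^\top\bv Q\bv g_j-\tr\bv Q\Big|\le\xi(\tr\bv Q+w).
\]
\end{fact}

Indeed, \cite[Lemma 1]{LM00} bounds the error by $O(\sqrt{L\norm{\bv Q}\tr(\bv Q)/R}+L\norm{\bv Q}/R)$. The next fact is \cite[Theorem 5.1]{AL17}, after shifting and rescaling the polynomial.

\begin{fact}[Step Polynomial]\label{fact:step}
Let $\gamma,\delta\in(0,1/2)$ and $a\in[0,1-\gamma]$. There is a polynomial $f:[0,1]\to[0,1]$ of degree $O(\gamma^{-1}\log(1/(\gamma\delta)))$ with $f\le\delta$ on $[0,a]$ and $f\ge1-\delta$ on $[a+\gamma,1]$. Its coefficients can be computed in time quadratic in its degree.
\end{fact}

\begin{fact}[Simultaneous Iteration \cite{MM15}]\label{fact:top}
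Given $\B$, $k$ and $\delta\in(0,1)$, in $\tilde O(\nnz(\B)k^2/\delta)$ time one can estimate $\sigma_1^2(\B),\dots,\sigma_k^2(\B)$ to additive error $\delta\norm{\B}^2$, with probability $99/100$.
\end{fact}

Taking $k=1$ and a median of $O(L)$ runs, we obtain w.h.p.\ a number $\lambda_0\in[\sigma_1,2\sigma_1]$ in $\tilde O(m)$ time.

\section{Ridge Regression via Row and Column Sampling}\label{sec:solver}

In Sections \ref{sec:solver} to \ref{sec:hist} we fix $p\in(0,1]$. Section \ref{sec:flat} defines flat matrices, and Section \ref{sec:twosided} shows that their random submatrices precondition one another. Section \ref{sec:chain} assembles these preconditioners into a solver.

\subsection{Flat Matrices}\label{sec:flat}

\begin{definition}[Scores and Flatness]\label{def:flat}
Let $\B=\bv U\Sig\bv V^\top$ be a compact SVD. The \emph{row scores} and \emph{column scores} of $\B$ are
\[
r_i(\B)\eqdef\big[(\B\B^\top)^{p/2}\big]_{ii}=\sum_k\bv U_{ik}^2\sigma_k^p(\B),\qquad
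c_j(\B)\eqdef\big[(\B^\top\B)^{p/2}\big]_{jj}=\sum_k\bv V_{jk}^2\sigma_k^p(\B).
\]
We call $\B$ \emph{flat} if all of its scores are at most $1$.
\end{definition}

Multiplying $\B$ by $z>0$ multiplies its scores by $z^p$. Any $\B$ with $\norm{\B}\le1$ is flat.

\begin{lemma}[Norm of a Flat Matrix]\label{lem:norm}
If $\B$ is flat and supported on $\A$, then $\norm{\B}\le s^{1/p}$.
\end{lemma}
\begin{proof}
Since $\B^\top\B\preceq\norm{\B}^{2-p}(\B^\top\B)^{p/2}$, each column has squared norm at most $\norm{\B}^{2-p}$. For a unit vector $\bv x$, Cauchy--Schwarz in each row gives
\[
\norm{\B\bv x}^2\le d_s(\A)\sum_{i,j}\B_{ij}^2\bv x_j^2\le d_s(\A)\norm{\B}^{2-p}.
\]
Hence $\norm{\B}^p\le d_s(\A)$. Also $|\B_{ij}|\le\sum_k\sigma_k(\B)|\bv U_{ik}\bv V_{jk}|\le\norm{\B}^{1-p}\sqrt{r_ic_j}$. So $\norm{\B}\le\norm{\B}_F\le\sqrt m\,\norm{\B}^{1-p}$, which gives $\norm{\B}^p\le\sqrt m$.
\end{proof}

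\subsection{Two-Sided Sampling}\label{sec:twosided}

Write $\B=\bv X\bv Y^\top$ with $\bv X=\bv U\Sig^{1/2}$ and $\bv Y=\bv V\Sig^{1/2}$. These factors appear only in the analysis. Call a diagonal matrix $\bv S$ \emph{$\lambda$-good for the rows} of $\B$ if
\[
-\tfrac16(\Sig+\lambda\I)\preceq\bv X^\top\bv S^2\bv X-\Sig\preceq\tfrac16(\Sig+\lambda\I).
\]
Define \emph{$\lambda$-good for the columns} in the same way with $\bv Y$. The identity is always good, and a $\lambda$-good matrix is $\lambda'$-good for all $\lambda'\ge\lambda$. A \emph{sampler of rate $q$} is a diagonal matrix whose diagonal entries are independently $q^{-1/2}$ with probability $q$ and $0$ otherwise.

\begin{lemma}[Uniform Samplers are Good]\label{lem:good}
Let $\B\in\R^{n\times d}$ be flat and let $C_1=36C_0^2$. A sampler of rate $\min\{1,C_1L\lambda^{-p}\}$ is w.h.p.\ $\lambda$-good for the rows of $\B$. The same holds for the columns.
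\end{lemma}
\begin{proof}
We may assume that the rate is below $1$. Let $\bv z_i=(\Sig+\lambda\I)^{-1/2}\bv X^\top\bv e_i$, so that $\sum_i\bv z_i\bv z_i^\top\preceq\I$. Since $x/(1+x)\le x^p$ for $x\ge0$,
\[
\norm{\bv z_i}^2=\sum_k\bv U_{ik}^2\frac{\sigma_k(\B)}{\sigma_k(\B)+\lambda}\le\lambda^{-p}r_i(\B)\le\lambda^{-p}.
\]
Fact \ref{fact:sample} gives $\norm{\sum_i(\bv S_{ii}^2-1)\bv z_i\bv z_i^\top}\le1/6$, which is the claim. The columns are symmetric.
\end{proof}

The next lemma is deterministic. It lets us resample the rows after the columns have been sampled, with no bound on the scores of the intermediate matrix.

\begin{lemma}[Resampling One Side]\label{lem:resample}
Let $\bv S,\bv S'$ be $\lambda$-good for the rows of $\B$, and let $\bv T$ be $\lambda$-good for its columns. Put $\bv G(\bv S)=(\bv S\B\bv T)^\top(\bv S\B\bv T)+\lambda^2\I$. Then
\[
\tfrac12\bv G(\bv S)\preceq\bv G(\bv S')\preceq2\bv G(\bv S)\qquad\text{and}\qquad\norm{\bv S\B\bv T}\le2(\norm{\B}+\lambda).
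\]
\end{lemma}
\begin{proof}
Both $\bv X^\top\bv S^2\bv X$ and $\bv Y^\top\bv T^2\bv Y$ are $\preceq2(\Sig+\lambda\I)$. The norm bound follows from $\norm{\bv S\B\bv T}\le\norm{\bv{SX}}\norm{\bv{TY}}$. We also get $\norm{\bv{TY}(\Sig+\lambda\I)^{-1/2}}^2\le2$. Comparing diagonal entries shows that $\Sig+\lambda\I\preceq2\Sig+\lambda^2(\Sig+\lambda\I)^{-1}$. Since $\bv Y\Sig\bv Y^\top=\B^\top\B$, we conclude that
\[
\bv{TY}(\Sig+\lambda\I)\bv Y^\top\bv T\preceq2\,\bv T\B^\top\B\bv T+2\lambda^2\I=2\,\bv G(\I).
\]
Therefore $\bv G(\bv S)-\bv G(\I)=\bv{TY}(\bv X^\top\bv S^2\bv X-\Sig)\bv Y^\top\bv T$ lies between $-\frac13\bv G(\I)$ and $\frac13\bv G(\I)$. The same holds for $\bv S'$, and the lemma follows.
\end{proof}

\subsection{The Recursive Solver}\label{sec:chain}

\begin{theorem}[Ridge Regression for Flat Matrices]\label{thm:solver}
Let $\B$ be flat and supported on $\A$. Let $\lambda>0$ and $2^{-O(L)}\le\delta\le1/2$. After $\tilde O(m)$ preprocessing time, w.h.p.\ we can apply a fixed $\delta$-inverse of $\B^\top\B+\lambda^2\I$ to any vector in time
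\[
\tilde O\big(m\Gamma_p(1+1/\lambda)\big).
\]
The same holds for $\B\B^\top+\lambda^2\I$.
\end{theorem}
\begin{proof}
We use only flatness, $\nnz(\B)\le m$, and the bound $\norm{\B}\le s^{1/p}$ of Lemma \ref{lem:norm}. These also hold for $\B^\top$, so it is enough to prove the first claim. Let $\delta_0=1/(34s^{2/p})$. We will apply a $\delta_0$-inverse of $\M_0=\B^\top\B+\I$ in $\tilde O(m\Gamma_p)$ time. For $\lambda\le1$ the theorem then follows from Fact \ref{fact:cheb}, because $\lambda^2\M_0\preceq\B^\top\B+\lambda^2\I\preceq\M_0$. For $\lambda>1$ we use the case $\lambda=1$ for the flat matrix $\B/\lambda$.

\medskip\noindent\emph{The chain.}
Let $\beta\ge2$ be a parameter chosen below. Let $h=O(L)$ be the least nonnegative integer with $\beta^h\ge s^{1/p}$. For $-1\le t\le h$ put $q_t=\min\{1,C_1L\beta^{-pt}\}$, so $q_{-1}=q_0=1$. Give every row and every column an independent uniform label in $[0,1]$. Let $\bv S_t$ and $\bv T_t$ be the samplers of rate $q_t$ that keep the rows and the columns with label at most $q_t$. By Lemma \ref{lem:good}, w.h.p.\ $\bv S_t$ and $\bv T_t$ are $\beta^t$-good for all $t$. For $0\le t\le h$ define
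\[
\B_t=\begin{cases}\bv S_{t-1}\B\,\bv T_t&t\text{ even},\\ \bv T_{t-1}\B^\top\bv S_t&t\text{ odd},\end{cases}
\qquad\M_t=\B_t^\top\B_t+\beta^{2t}\I,
\]
and for $t<h$ let $\bv K_t=\B_{t+1}\B_{t+1}^\top+\beta^{2t+2}\I$. The matrices $\B_t$ and $\B_{t+1}^\top$ differ only in their left sampler. So Lemma \ref{lem:resample}, applied to $\B$ or $\B^\top$ with parameter $\beta^{t+1}$, shows that $\bv K_t$ is within a factor $2$ of $\B_t^\top\B_t+\beta^{2t+2}\I$. Together with the norm bound of that lemma, this gives
\begin{equation}\label{eq:chain}
\tfrac12\M_t\preceq\bv K_t\preceq2\beta^2\M_t,\qquad\norm{\B_t}\le2(s^{1/p}+\beta^t)\le4s^{1/p}\beta^t.
\end{equation}

Let $m_t=\nnz(\B_t)$, and let $J_t$ index the nonzero columns of $\B_t$. The samples are nested, so $m_{t+1}\le m_t$ and every nonzero row of $\B_{t+1}$ is indexed by $J_t$. Thus $\M_t$ and $\bv K_t$ act as multiples of the identity on the coordinates outside $J_t$. From now on we restrict both to $J_t$, and we restrict $\B_{t+1}$ to $J_t\times J_{t+1}$. The bounds \eqref{eq:chain} still hold, and vectors at level $t$ now have length at most $m_t$. Levels with $m_t=0$ are skipped. At level $0$, the omitted coordinates are solved exactly in $O(m)$ time.

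\medskip\noindent\emph{The recursion.}
We define a $\delta_0$-inverse $\bv Z_t$ of $\M_t$ for $t=h,\dots,0$. Since $\norm{\B_h}\le4\beta^h$, we have $\beta^{2h}\I\preceq\M_h\preceq17\beta^{2h}\I$. So Fact \ref{fact:cheb} gives $\bv Z_h$ with $O(L)$ iterations. For $t<h$, the Woodbury identity states that
\[
\bv K_t^{-1}=\beta^{-2t-2}\big(\I-\B_{t+1}\M_{t+1}^{-1}\B_{t+1}^\top\big).
\]
Let $\bv Z_t'$ be the right hand side with $\bv Z_{t+1}$ in place of $\M_{t+1}^{-1}$. Since $\B_{t+1}\M_{t+1}^{-1}\B_{t+1}^\top\preceq\I$, we have $\norm{\bv Z_t'-\bv K_t^{-1}}\le\delta_0\beta^{-2t-2}$. By \eqref{eq:chain}, $\norm{\bv K_t}\le17s^{2/p}\beta^{2t+2}$. Hence $\bv Z_t'$ is a $\frac12$-inverse of $\bv K_t$, and
\[
\frac1{4\beta^2}\M_t^{-1}\preceq\bv Z_t'\preceq3\M_t^{-1}.
\]
Fact \ref{fact:cheb} with preconditioner $\bv Z_t'$ now gives $\bv Z_t$ with $O(\beta L)$ iterations.

\medskip\noindent\emph{The runtime.}
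Let $\mathcal T_t$ be the cost of applying $\bv Z_t$, with $\mathcal T_{h+1}=0$. There is a constant $C_2\ge2$, independent of $\beta$, such that $\mathcal T_t\le C_2\beta L(m_t+\mathcal T_{t+1})$. Hence
\[
\mathcal T_0\le\mathcal W\eqdef\sum_{t=0}^h(C_2\beta L)^{t+1}m_t.
\]
Rows and columns are sampled independently, so $\E m_t\le mq_{t-1}q_t\le m(C_1L)^2\beta^{p-2pt}$. Let $\zeta=2p-1$ if $p>1/2$ and $\zeta=p\eta$ otherwise. Choose $\beta=(C_2L)^{1/\zeta}=\tilde O(1)$, so that $C_2\beta L=\beta^{1+\zeta}$. Then
\[
\E\mathcal W=\tilde O(m)\cdot\sum_{t=0}^h\beta^{t(1+\zeta-2p)}.
\]
If $p>1/2$, every term of the sum is $1$. If $p\le1/2$, we use $\beta^h\le\beta s^{1/p}$ to bound every term by $(\beta s^{1/p})^{1-2p+p\eta}=\tilde O(\Gamma_p)$. In both cases $\E\mathcal W=\tilde O(m\Gamma_p)$.

Building a chain and computing its $\mathcal W$ takes $\tilde O(m)$ time. We build $O(L)$ independent chains and keep the one with the least $\mathcal W$. W.h.p.\ all their samplers are good and, by Markov's inequality, the chosen chain has $\mathcal W\le2\E\mathcal W$.
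\end{proof}

\section{Flattening via Row and Column Reweighting}\label{sec:flatten}

We now make an arbitrary matrix flat. Section \ref{sec:scores} shows how scores respond to reweighting and how to find the large ones. Section \ref{sec:flatalg} gives the algorithm, and derives the spectral filter used in the rest of the paper.

\subsection{Finding Heavy Rows and Columns}\label{sec:scores}

\begin{lemma}[Monotonicity of Scores]\label{lem:mono}
For any $\B$ and any diagonal $\bv W\succeq\I$,
\[
r_i(\bv W\B)\le\bv W_{ii}^2\,r_i(\B)\qquad\text{and}\qquad c_j(\bv W\B)\ge c_j(\B)\qquad\text{for all }i,j.
\]
\end{lemma}
\begin{proof}
A change of variables shows that $\sigma^p=a\int_0^\infty\rho(\sigma/\lambda)\lambda^{p-1}d\lambda$ for all $\sigma\ge0$, with a constant $a>0$. Let $\bv b_i^\top$ be row $i$ of $\B$, and let $\bv R_\lambda=(\B^\top\bv W^2\B+\lambda^2\I)^{-1}$. Then
\[
r_i(\bv W\B)=a\bv W_{ii}^2\int_0^\infty\bv b_i^\top\bv R_\lambda\bv b_i\,\lambda^{p-1}d\lambda,\qquad
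c_j(\bv W\B)=a\int_0^\infty\big(1-\lambda^2[\bv R_\lambda]_{jj}\big)\lambda^{p-1}d\lambda.
\]
Both claims follow from $\bv R_\lambda\preceq(\B^\top\B+\lambda^2\I)^{-1}$.
\end{proof}

\begin{lemma}[Heavy Rows]\label{lem:heavy}
There is a constant $\nu\in(0,1)$ with the following property. Given a flat $\B$ supported on $\A$, in $\tilde O(m\Gamma_p)$ time we can find a set $H$ of rows such that w.h.p.
\[
r_i(\B)\le1/4\ \text{ for all }i\notin H\qquad\text{and}\qquad|H|\le E_p(\B,\nu).
\]
The same holds for columns.
\end{lemma}
\begin{proof}
Let $t$ range over the integers from $t_0=-\lceil3/p\rceil$ to $\lceil\log_2s^{1/p}\rceil$. Put $\phi(\sigma)=\sum_t2^{tp}\rho(\sigma/2^t)^2$. Since $\rho(x)^2\le\min\{1,x^4\}$, summing two geometric series gives $\phi(\sigma)\le C_3\sigma^p$ for a constant $C_3\ge1$. If $2^{t_0}\le\sigma\le s^{1/p}$, then the term $t=\lfloor\log_2\sigma\rfloor$ alone is at least $\sigma^p/8$. If $\sigma<2^{t_0}$, then $\sigma^p\le1/8$. So $\sigma^p\le8\phi(\sigma)+1/8$ for every singular value $\sigma$ of $\B$.

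Let $\bv P_t=\I-4^t(\B\B^\top+4^t\I)^{-1}$ and
\[
y_i=\sum_t2^{tp}\norm{\bv P_t\bv e_i}^2=\sum_k\bv U_{ik}^2\,\phi(\sigma_k(\B)).
\]
Since $\sum_k\bv U_{ik}^2\le1$, we have
\begin{equation}\label{eq:proxy}
y_i/C_3\le r_i(\B)\le8y_i+1/8.
\end{equation}

To estimate the $y_i$, replace the inverse in $\bv P_t$ by a $\delta$-inverse from Theorem \ref{thm:solver}. The result is a symmetric $\tilde{\bv P}_t$ with $\norm{\tilde{\bv P}_t-\bv P_t}\le\delta$. It can be applied in $\tilde O(m\Gamma_p)$ time, because $2^t=\Omega(1)$. The replacement changes each $y_i$ by at most $3\delta\sum_t2^{tp}$, which is at most $1/512$ for a suitable $\delta=2^{-O(L)}$. Averaging $(\tilde{\bv P}_t\bv g)_i^2$ over $O(L)$ Gaussian vectors $\bv g$ estimates all the $\norm{\tilde{\bv P}_t\bv e_i}^2$ within a factor $2$, by Fact \ref{fact:trace} with $\bv Q$ of rank one, $w=\tr\bv Q$ and $\xi=1/4$. So in $\tilde O(m\Gamma_p)$ time we obtain numbers $\tilde y_i$ with
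\[
\tfrac12\big(y_i-\tfrac1{512}\big)\le\tilde y_i\le2\big(y_i+\tfrac1{512}\big).
\]

Let $H=\{i:\tilde y_i\ge3/512\}$. If $r_i(\B)>1/4$, then $y_i>8/512$ by \eqref{eq:proxy}, so $i\in H$. If $i\in H$, then $y_i\ge1/1024$, so $r_i(\B)\ge2\nu^p$ for $\nu=(2048C_3)^{-1/p}$. The singular values that are at most $\nu$ contribute at most $\nu^p$ to $r_i(\B)$. Therefore
\[
|H|\,\nu^p\le\sum_{i\in H}\ \sum_{k:\,\sigma_k(\B)>\nu}\bv U_{ik}^2\sigma_k^p(\B)\le\sum_{k:\,\sigma_k(\B)>\nu}\sigma_k^p(\B)=\nu^pE_p(\B,\nu).\qedhere
\]
\end{proof}

\subsection{The Flattening Algorithm}\label{sec:flatalg}

\begin{algorithm}[ht]
\caption{Flattening}\label{alg:flatten}
{\bf Input:} $\A\in\R^{n\times d}$ and a scale $\Lambda>0$.\\
{\bf Output:} A reweighted matrix $\hat\A$ and a number $\hat\Lambda$ such that $\hat\A/\hat\Lambda$ is flat.
\begin{algorithmic}
\State Set $h=\max\{1,\lceil\log_2(\norm{\A}_F/\Lambda)\rceil\}$, $\hat\Lambda=(2h)^{1/p}\Lambda/\nu$ and $\B=2^{-h}\A/\hat\Lambda$.
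\For{$h$ rounds}
\State Find a set of rows of $\B$ by Lemma \ref{lem:heavy}, and halve these rows.
\State Find a set of columns of the new $\B$ by Lemma \ref{lem:heavy}, and halve these columns.
\State Set $\B=2\B$.
\EndFor
\State\Return $\hat\A=\hat\Lambda\B$ and $\hat\Lambda$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Flattening]\label{thm:flatten}
Let $\Lambda\ge2^{-O(L)}\norm{\A}_F$. W.h.p., Algorithm \ref{alg:flatten} runs in $\tilde O(m\Gamma_p)$ time and returns $\hat\Lambda=\tilde O(\Lambda)$ and a matrix $\hat\A$ supported on $\A$, such that $\hat\A/\hat\Lambda$ is flat and, for some integer $0\le b\le E_p(\A,\Lambda)$,
\[
\sigma_{i+b}(\A)\le\sigma_i(\hat\A)\le\sigma_i(\A)\qquad\text{for all }i.
\]
\end{theorem}
\begin{proof}
We first show that $\B$ is always flat, so that Lemma \ref{lem:heavy} applies. Initially $\norm{\B}\le1$. Suppose that $\B$ is flat at the start of a round. Let $H$ be the chosen set of rows, and let $\B'$ and $\B''$ be the matrices after the first and second halving steps.

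We have $2\B'=\bv W\B$, where $\bv W_{ii}=1$ for $i\in H$ and $\bv W_{ii}=2$ otherwise. By Lemma \ref{lem:mono}, $r_i(2\B')\le r_i(\B)\le1$ for $i\in H$, and $r_i(2\B')\le4r_i(\B)\le1$ for $i\notin H$. So all row scores of $\B'$ are at most $2^{-p}$. By the second part of Lemma \ref{lem:mono}, halving rows does not increase column scores. Hence $\B'$ is flat. The same argument, transposed, shows that the column scores of $\B''$ are at most $2^{-p}$, and that its row scores are at most those of $\B'$. Thus $2\B''$ is flat, which completes the induction.

Throughout the algorithm, $\B=2^{-j}\bv D_1\A\bv D_2/\hat\Lambda$ with $j\ge0$ and diagonal matrices $0\prec\bv D_1,\bv D_2\preceq\I$. So $\sigma_i(\B)\le\sigma_i(\A)/\hat\Lambda$ for all $i$. By \eqref{eq:Ep}, each of the $2h$ chosen sets has size at most
\[
E_p(\A,\nu\hat\Lambda)\le E_p(\A,\Lambda)/(2h).
\]
At the end $j=0$, so $\hat\A=\bv D_1\A\bv D_2$ agrees with $\A$ outside a total of $b\le E_p(\A,\Lambda)$ rows and columns. Then $\rank(\A-\hat\A)\le b$, and Weyl's inequality gives $\sigma_{i+b}(\A)\le\sigma_i(\hat\A)$. The bounds on the runtime and on $\hat\Lambda$ follow from $h=O(L)$.
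\end{proof}

\begin{corollary}[Spectral Filter]\label{cor:filter}
Let $2^{-O(L)}\norm{\A}_F\le\lambda\le\Lambda$ and $2^{-O(L)}\le\delta\le1$. After $\tilde O(m\Gamma_p)$ preprocessing time, w.h.p.\ we can apply a fixed symmetric matrix $0\preceq\bv P\preceq\I$ to any vector in $\tilde O(m\Gamma_p\Lambda/\lambda)$ time. For some integer $0\le b\le E_p(\A,\Lambda)$, its eigenvalues $\pi_1\ge\dots\ge\pi_d$ satisfy
\[
\rho(\sigma_{i+b}/\lambda)\le\pi_i\le\rho(\sigma_i/\lambda)+\delta.
\]
\end{corollary}
\begin{proof}
Run Algorithm \ref{alg:flatten} and let $\M=\hat\A^\top\hat\A+\lambda^2\I$. Apply Theorem \ref{thm:solver} to $\hat\A/\hat\Lambda$ with parameter $\lambda/\hat\Lambda$. After rescaling, this gives a $\frac\delta2$-inverse $\bv Z$ of $\M$ with the stated cost. Put $\bv P=\I-\lambda^2\bv Z/(1+\delta/2)$ and $\bv P_0=\I-\lambda^2\M^{-1}$. Then $\bv P\preceq\I$ and $\bv P_0\preceq\bv P\preceq\bv P_0+\delta\I$. The eigenvalues of $\bv P_0$ are $\rho(\sigma_i(\hat\A)/\lambda)$, so the claim follows from Theorem \ref{thm:flatten}.
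\end{proof}

\section{Approximating the Spectrum via Spectral Filters}\label{sec:hist}

Section \ref{sec:histalg} uses the filter to compute a cumulative histogram of the spectrum, following the step function approach of \cite{MNSUW18}. Section \ref{sec:list} converts the histogram to a list of singular values, and Section \ref{sec:apps} evaluates norms and spectral sums on that list.

\subsection{Approximate Spectral Histogram}\label{sec:histalg}

We count singular values above the thresholds $\lambda_t=(1-\epsilon)^t\lambda_0$, where $\lambda_0\in[\sigma_1,2\sigma_1]$. Thresholds in the same dyadic interval share one filter.

\begin{algorithm}[ht]
\caption{Approximate Cumulative Histogram}\label{alg:hist}
{\bf Input:} $\A\in\R^{n\times d}$, $\epsilon\in(0,1/2)$ and thresholds $\lambda_t=(1-\epsilon)^t\lambda_0$ for $0\le t\le T$.\\
{\bf Output:} Estimates $\tilde N_t$ of the counts $N(\lambda_t)$.
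\begin{algorithmic}
\State Set $\xi=\epsilon/11$ and $\delta=\xi/d$.
\For{$\lambda=\lambda_0,\lambda_0/2,\lambda_0/4,\dots$ with $\lambda\ge\lambda_T$}
\State Set $\Lambda=\min\{\lambda_0,\xi^{-1/p}\lambda\}$, $w=(\Lambda/\lambda)^p$ and $R=\lceil CL/(\xi^2w)\rceil$.
\State Build $\bv P$ by Corollary \ref{cor:filter} with parameters $\lambda,\Lambda,\delta$. Draw Gaussian vectors $\bv g_1,\dots,\bv g_R$.
\For{each $t\le T$ with $\lambda/2<\lambda_t\le\lambda$}
\State Let $f_t$ be the polynomial of Fact \ref{fact:step} with $a=\rho(\lambda_{t+1}/\lambda)+\delta$ and $\gamma=\epsilon/10$.
\State Set $X_t=\frac1R\sum_j\bv g_j^\top f_t(\bv P)\bv g_j$ and $\tilde N_t=\max\{0,\lceil(1-\xi)X_t-2\xi w\rceil\}$.
\EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Histogram Approximation]\label{thm:hist}
Let $T=O(L/\epsilon)$. W.h.p., Algorithm \ref{alg:hist} runs in $\tilde O(m\Gamma_p\epsilon^{-2-1/p})$ time, and for all $0\le t\le T$,
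\[
N(\lambda_t)-\epsilon E_p(\A,\lambda_t)\le\tilde N_t\le N(\lambda_{t+1}).
\]
\end{theorem}
\begin{proof}
Fix $t$ and the corresponding $\lambda$. Note that $1\le w\le1/\xi$. Since $\rho'\ge2/5$ on $[1/4,1]$,
\[
\rho(\lambda_t/\lambda)-\rho(\lambda_{t+1}/\lambda)\ge\epsilon/5\ge\delta+\gamma.
\]
So Corollary \ref{cor:filter} gives $\pi_i\le a$ for $i>N(\lambda_{t+1})$, and $\pi_i\ge a+\gamma$ for $i\le N(\lambda_t)-b$. As $d\delta=\xi$, the trace $\tau=\tr f_t(\bv P)$ satisfies
\[
N(\lambda_t)-b-\xi\le\tau\le N(\lambda_{t+1})+\xi.
\]
Fact \ref{fact:trace} gives $|X_t-\tau|\le\xi(\tau+w)$. Using $w\ge1$, we obtain
\begin{equation}\label{eq:count}
(1-2\xi)N(\lambda_t)-b-4\xi w\le(1-\xi)X_t-2\xi w\le N(\lambda_{t+1}).
\end{equation}
The upper bound on $\tilde N_t$ follows because $N(\lambda_{t+1})$ is a nonnegative integer.

The lower bound is trivial if $\lambda_t\ge\sigma_1$. Otherwise write $E=E_p(\A,\lambda_t)$. Then $N(\lambda_t)\le E$ and $w\le(2\sigma_1/\lambda_t)^p\le2E$. If $\Lambda=\lambda_0$, then $b=0$. If not, then $\Lambda\ge\xi^{-1/p}\lambda_t$, and $b\le\xi E$ by \eqref{eq:Ep}. So the left side of \eqref{eq:count} is at least $N(\lambda_t)-11\xi E$, as required.

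For the runtime, there are $O(L)$ values of $\lambda$. For each one, all the $X_t$ are linear combinations of the moments $\frac1R\sum_j\bv g_j^\top\bv P^k\bv g_j$ with $k\le\tilde O(1/\epsilon)$. Computing these moments takes time
\[
\tilde O\left(\frac1{\epsilon^2w}\cdot\frac1\epsilon\cdot m\Gamma_pw^{1/p}\right)=\tilde O\big(m\Gamma_p\epsilon^{-2-1/p}\big),
\]
since $p\le1$ and $w\le1/\xi$. Computing the $O(1/\epsilon)$ polynomials takes $\tilde O(\epsilon^{-3})$ time.
\end{proof}

\subsection{From Histograms to Singular Values}\label{sec:list}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Run Algorithm \ref{alg:hist} with the least $T$ such that $(1-\epsilon)^{pT}\le\epsilon/(2d)$. Then $T=O(L/\epsilon)$ and $\lambda_T^p\le\epsilon\sigma_1^p/d$. For $i\le d$ define
\[
\tilde\sigma_i=\max\{\lambda_{t+1}:\tilde N_t\ge i\},
\]
with $\tilde\sigma_i=0$ if the set is empty. This list is nonincreasing and takes $O(d+T)$ time to form. If $\tilde N_t\ge i$, then $N(\lambda_{t+1})\ge i$. Hence $\tilde\sigma_i\le\sigma_i$.

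Write $F_j=\sum_{i\le j}\sigma_i^p$. Consider any $j$ with $\sigma_j>\lambda_T$, and let $t$ be the least index with $\lambda_t<\sigma_j$. Then $1\le t\le T$ and $\lambda_t\ge(1-\epsilon)\sigma_j\ge\sigma_j/2$. By Theorem \ref{thm:hist},
\begin{equation}\label{eq:prefix}
\tilde N_t\ge\sum_{i\le N(\lambda_t)}\left(1-\epsilon\frac{\sigma_i^p}{\lambda_t^p}\right)\ge j-\frac{2\epsilon F_j}{\sigma_j^p},
\end{equation}
because the terms with $i>j$ are nonnegative. Moreover, the first $\tilde N_t$ of the values $\tilde\sigma_i$ are at least $\lambda_{t+1}\ge(1-2\epsilon)\sigma_j$.

Now fix $k\le d$, and for $x>0$ let
\[
J(x)=|\{i\le k:\sigma_i^p>x\}|,\qquad\tilde J(x)=|\{i\le k:\tilde\sigma_i^p>(1-2\epsilon)x\}|.
\]
We claim that $\tilde J(x)\ge J(x)-2\epsilon F_k/x$ for all $x\ge\epsilon F_k/k$. This is trivial if $J(x)=0$. Otherwise $j=J(x)$ satisfies $\sigma_j^p>x\ge\lambda_T^p$, and the claim follows from \eqref{eq:prefix} and $(1-2\epsilon)^p\ge1-2\epsilon$. Since $\int_0^{F_k}J(x)\,dx=F_k$ and $J\le k$, we get
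\[
\frac1{1-2\epsilon}\sum_{i\le k}\tilde\sigma_i^p=\int_0^\infty\tilde J(x)\,dx\ge\int_{\epsilon F_k/k}^{F_k}\left(J(x)-\frac{2\epsilon F_k}x\right)dx\ge\left(1-\epsilon-2\epsilon\ln\frac k\epsilon\right)F_k.
\]
The relative error is $O(\epsilon L)$. Running the algorithm with $c\epsilon/L$ in place of $\epsilon$, for a small constant $c$, gives the stated bound. The claim about norms is Corollary \ref{cor:norms} below.
\end{proof}

\subsection{Application to Unitarily Invariant Norms and Spectral Sums}\label{sec:apps}

Every unitarily invariant norm has the form $\Phi(\sigma_1,\sigma_2,\dots)$, where $\Phi$ is a norm that is invariant under permutations and sign changes. The algorithm does not need to know $\Phi$.

\begin{corollary}[Unitarily Invariant Norms]\label{cor:norms}
The list of Theorem \ref{thm:main} with $p=1$ satisfies $(1-\epsilon)\Phi(\sigma)\le\Phi(\tilde\sigma)\le\Phi(\sigma)$ for every such $\Phi$. It also satisfies $\sum_i|\sigma_i-\tilde\sigma_i|\le\epsilon\norm{\A}_1$.
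\end{corollary}
\begin{proof}
Let $x,y$ be nonnegative and nonincreasing, with $\sum_{i\le k}x_i\le\sum_{i\le k}y_i$ for all $k$. The Ky Fan dominance theorem \cite[Chapter IV]{Bha97} states that $\Phi(x)\le\Phi(y)$. Apply it to the pairs $((1-\epsilon)\sigma,\tilde\sigma)$ and $(\tilde\sigma,\sigma)$. The last claim is the case $k=d$ of the partial sum bound.
\end{proof}

The next corollary covers the bounded Orlicz sums considered in \cite{MNSUW18}, with no assumption on row sparsity.

\begin{corollary}[Spectral Sums]\label{cor:sums}
Let $f\ge0$ with $f(0)=0$. Suppose that $f(x)/x^p$ is nondecreasing and $f(x)/x^{p'}$ is nonincreasing on $(0,\infty)$, for some $p'\ge p$. Then the list of Theorem \ref{thm:main} satisfies
\[
(1-\epsilon p'/p)\,\Sum_f(\A)\le\sum_if(\tilde\sigma_i)\le\Sum_f(\A).
\]
\end{corollary}
\begin{proof}
The upper bound holds because $f$ is nondecreasing. For $\sigma_i>0$ let $a_i=f(\sigma_i)/\sigma_i^p$. Then
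\[
f(\sigma_i)-f(\tilde\sigma_i)\le f(\sigma_i)\big(1-(\tilde\sigma_i/\sigma_i)^{p'}\big)\le\frac{p'}p\,a_i(\sigma_i^p-\tilde\sigma_i^p).
\]
The $a_i$ are nonnegative and nonincreasing. So summation by parts and Theorem \ref{thm:main} give $\sum_ia_i(\sigma_i^p-\tilde\sigma_i^p)\le\epsilon\sum_ia_i\sigma_i^p=\epsilon\,\Sum_f(\A)$.
\end{proof}

\section{Barriers}\label{sec:lower}

Krylov methods solve a general $n\times n$ system of condition number $\kappa$ with $\tilde O(\kappa)$ matrix-vector products, and this number of products is necessary \cite{DEM26}. At the same cost they solve the following \emph{numerical rank problem}: given $\B\in\R^{n\times n}$ with $\norm{\B}\le1$, decide whether $\rank(\B)\le n/2$ or $\sigma_n(\B)\ge1/\kappa$. When $\kappa$ is a small power of $n$, we know of no polynomially faster algorithm for either problem, even with access to the entries. We reduce these problems to improvements of our results.

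\subsection{The Threshold $p=1/2$}

\begin{proposition}[Flat Systems Encode General Systems]\label{prop:half}
Suppose that for some $p\in(0,1]$, Theorem \ref{thm:solver} holds with $m^{o(1)}$ in place of $\Gamma_p$. Then any nonsingular system $\B\bv x=\bv y$ with singular values in $[1,\kappa]$ can be solved to inverse polynomial accuracy in $(\nnz(\B)\kappa^{2p})^{1+o(1)}$ time.
\end{proposition}
\begin{proof}
Let $k=\lceil\kappa^p\rceil$, let $\bv u\in\R^k$ have all entries $k^{-1/2}$, and let $\B'=\B\otimes\bv u\bv u^\top$. Each score of $\B'$ is a score of $\B$ divided by $k$, so it is at most $\kappa^p/k\le1$. Thus $\B'$ is flat, and it has $k^2\nnz(\B)$ nonzeros. With $\bv J=\I\otimes\bv u$,
\[
\bv J^\top(\B'^\top\B'+\I)^{-1}\bv J=(\B^\top\B+\I)^{-1}.
\]
So a $\frac12$-inverse of $\B'^\top\B'+\I$ gives a $\frac12$-inverse of $\B^\top\B+\I$. The latter matrix is within a factor $2$ of $\B^\top\B$. Fact \ref{fact:cheb} then solves the normal equations in logarithmically many iterations.
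\end{proof}

This is a barrier for the solver only. It does not exclude a different route to Schatten norms with $p<1/2$.

\subsection{The Dependence on $\epsilon$}

\begin{proposition}[Schatten Norms Decide Numerical Rank]\label{prop:eps}
Fix $p>0$ that is not an even integer. The numerical rank problem reduces to $O(1)$ approximations of $\norm{\cdot}_p^p$, with relative error $\epsilon=\Theta(\kappa^{-p})$, on matrices with at most $\nnz(\B)+n$ nonzeros.
\end{proposition}
\begin{proof}
Let $\ell=\lceil p\rceil$, and for $x\ge0$ let $g(x)=\sum_{j=0}^\ell(-1)^{\ell-j}\binom\ell j(x+j)^{p/2}$. For $x>0$,
\[
g(x)=\prod_{j=0}^{\ell-1}\Big(\frac p2-j\Big)\cdot\int_{[0,1]^\ell}(x+u_1+\dots+u_\ell)^{p/2-\ell}\,du.
\]
The product is nonzero and the exponent is negative. As $g$ is continuous at $0$, it has constant sign on $[0,\infty)$, and $|g|$ decreases from $|g(0)|>0$ to $0$. Choose a constant $K\ge1$ with $|g(K^2)|\le|g(0)|/4$, and let $\lambda=1/(K\kappa)$. Let $\B^{(j)}$ be $\B$ stacked on top of $\sqrt j\lambda\I$. Then $\norm{\B^{(j)}}_p^p=O(n)$ for $j\le\ell$, and
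\[
\Big|\sum_{j=0}^\ell(-1)^{\ell-j}\binom\ell j\norm{\B^{(j)}}_p^p\Big|=\lambda^p\sum_{i=1}^n\big|g(\sigma_i^2(\B)/\lambda^2)\big|.
\]
This is at least $\lambda^pn|g(0)|/2$ if $\rank(\B)\le n/2$, and at most $\lambda^pn|g(0)|/4$ if $\sigma_n(\B)\ge1/\kappa$. Relative error $c\lambda^p$, for a small constant $c$, separates the two cases.
\end{proof}

So a runtime of $\tilde O(m\epsilon^{-c}+\poly(1/\epsilon))$ with $c<1/p$ would solve the numerical rank problem in $\tilde O((\nnz(\B)+n)\kappa^{cp}+\poly(\kappa))$ time, with $cp<1$. For large $p$ there is also evidence that the additive term in Theorem \ref{thm:schatten} is needed. By \cite[Section 5.2]{MNSUW18}, a runtime of $\tilde O(m\epsilon^{-1/p})$ for some $p>2$ would detect triangles in $n^{2+13/p+o(1)}$ time.

\section{Improved Error Dependence via Rational Approximation}\label{sec:schatten}

In this section $p>0$ is any constant and $\ell=\lceil p\rceil$. We invoke earlier results with the exponent $p_0=\min\{p,1\}$, noting that $\Gamma_{p_0}=\Gamma_p$. Corollary \ref{cor:sums} at constant accuracy lets us rescale $\A$, in $\tilde O(m\Gamma_p)$ time, so that
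\[
1/2\le\norm{\A}_p^p\le1.
\]
Since $x^p$ is smooth away from zero, we do not need sharp steps. We use instead the sums
\[
\Psi(\lambda)\eqdef\lambda^p\sum_{i=1}^d\rho(\sigma_i/\lambda)^\ell.
\]
From $\rho(x)^\ell\le\min\{1,x^p,x^{2p}\}$ we get
\begin{equation}\label{eq:psi}
\Psi(\lambda)\le\min\{d\lambda^p,\,1,\,\lambda^{-p}\}.
\end{equation}

\begin{lemma}[Quadrature]\label{lem:quad}
There are $O(L^2)$ explicit nodes $\lambda$ with $\epsilon/d\le\lambda^p\le1/\epsilon$, and positive weights of total $O(L)$, such that the weighted sum of the values $\Psi(\lambda)$ is $\norm{\A}_p^p\pm O(\epsilon)$.
\end{lemma}
\begin{proof}
Let $\psi(u)=e^{pu}(1+e^{2u})^{-\ell}$, and let $a=\int_\R\psi$, a positive constant. In the strip $|\mathrm{Im}\,u|\le\pi/4$ we have $\mathrm{Re}\,e^{2u}\ge0$, so $|1+e^{2u}|\ge\max\{1,|e^{2u}|\}$. Hence $\psi$ is analytic there, and $|\psi(u)|\le e^{-p|\mathrm{Re}\,u|}$. The error bound for the trapezoidal rule on functions analytic in a strip \cite[Theorem 5.1]{TW14} gives, for every real shift $v$ and step $\tau>0$,
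\[
\Big|\tau\sum_{t\in\mathbb Z}\psi(\tau t-v)-a\Big|\le\frac{4/p}{e^{\pi^2/(2\tau)}-1}.
\]
For $\tau=1/L$ the right side is $O(\epsilon)$. For $\sigma>0$ we have $\lambda^p\rho(\sigma/\lambda)^\ell=\sigma^p\psi(\ln\lambda-\ln\sigma)$. Summing over the singular values gives
\[
\frac\tau a\sum_{t\in\mathbb Z}\Psi(e^{\tau t})=\norm{\A}_p^p\pm O(\epsilon).
\]
By \eqref{eq:psi} and $\tau\sum_{j\ge0}e^{-p\tau j}=O(1)$, the nodes outside the stated range contribute $O(\epsilon)$. There remain $O(L/\tau)$ nodes, each of weight $\tau/a$.
\end{proof}

\begin{lemma}[One Node via Trace Estimation]\label{lem:node}
Let $\epsilon/d\le\lambda^p\le1/\epsilon$ and $z=\max\{1,\lambda^{-p}\}$. W.h.p.\ we can estimate $\Psi(\lambda)$ to additive error $O(\epsilon)$ in time
\[
\tilde O\left(m\Gamma_p\cdot\min\{z,1/\epsilon\}^{1/p}\cdot\Big(1+\frac1{\epsilon^2z}\Big)\right).
\]
\end{lemma}
\begin{proof}
Apply Corollary \ref{cor:filter} with $\Lambda=\min\{z,1/\epsilon\}^{1/p}\lambda$ and $\delta=\epsilon^2/d$. If $z\le1/\epsilon$, then $\Lambda\ge1\ge\sigma_1$ and $b=0$. Otherwise
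\[
b\le E_{p_0}(\A,\Lambda)\le E_p(\A,\Lambda)\le\Lambda^{-p}=\epsilon\lambda^{-p}.
\]
Let $\bv Q=\lambda^p\bv P^\ell$. The function $x^\ell$ is $\ell$-Lipschitz on $[0,1]$, so
\[
\Psi(\lambda)-b\lambda^p\le\tr\bv Q\le\Psi(\lambda)+\ell d\delta\lambda^p.
\]
Thus $\tr\bv Q=\Psi(\lambda)\pm O(\epsilon)=O(1)$, and $\norm{\bv Q}\le\min\{\lambda^p,\tr\bv Q\}=O(1/z)$. Fact \ref{fact:trace} with $\xi=\epsilon$ and $w=1$ estimates $\tr\bv Q$ to error $O(\epsilon)$ from $\tilde O(1+1/(\epsilon^2z))$ samples. Each sample needs $\ell$ products with $\bv P$.
\end{proof}

Many samples are needed only when $\lambda^p>\epsilon^2$. At those nodes only $\poly(1/\epsilon)$ singular values matter. We compute them directly, after sparsifying $\A$ according to its row and column norms in the spirit of \cite{FKV04}.

\begin{lemma}[Top Singular Values]\label{lem:top}
Let $\norm{\A}_p\le1$, $k\ge1$ and $\delta\in(0,1)$, with $k/\delta\le2^{O(L)}$. W.h.p.\ we can estimate $\sigma_1^2,\dots,\sigma_k^2$ to additive error $\delta$ in $\tilde O(m+\poly(k/\delta))$ time.
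\end{lemma}
\begin{proof}
Schatten norms are nonincreasing in $p$, so we may assume $p\ge2$. Let $q=\delta/k^2$ and $\theta=cq^3\delta^4/L^3$, for a small constant $c$. Call a row or column of $\A$ \emph{long} if its squared norm exceeds $\theta$. By Jensen's inequality, $\sum_i[\A\A^\top]_{ii}^{p/2}\le\norm{\A}_p^p\le1$. So there are at most $\theta^{-p/2}$ long rows, and likewise at most $\theta^{-p/2}$ long columns. Let the diagonal matrices $\bv S$ and $\bv T$ keep the long rows and columns with weight $1$, and sample the others independently at rate $q$. Then $\E\nnz(\bv S\A\bv T)\le qm+\theta^{-p}$.

Fact \ref{fact:sample}, applied to the rows of $\A$, gives
\[
\norm{\A^\top\bv S^2\A-\A^\top\A}\le\delta_1\eqdef C_0\sqrt{L\theta/q}=C_0\sqrt c\,q\delta^2/L.
\]
For small $c$ we have $\theta\le\delta_1\le\delta/4$. So $\norm{\bv S\A}^2\le2$, and each column that is not long has squared norm at most $2\delta_1$ in $\bv S\A$. Fact \ref{fact:sample}, applied to the columns of $\bv S\A$, now gives
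\[
\norm{\bv S\A\bv T^2\A^\top\bv S-\bv S\A\A^\top\bv S}\le C_0\sqrt{2L\delta_1/q}\le\delta/4.
\]
By Weyl's inequality, $|\sigma_i^2(\bv S\A\bv T)-\sigma_i^2|\le\delta/2$ for all $i$.

If $\nnz(\bv S\A\bv T)>100(qm+\theta^{-p})$, we return zeros. Otherwise we apply Fact \ref{fact:top} to $\bv S\A\bv T$ with accuracy $\delta/4$. This takes $\tilde O((qm+\theta^{-p})k^2/\delta)=\tilde O(m+\poly(k/\delta))$ time. The procedure succeeds with probability at least $9/10$, and we take coordinatewise medians of $O(L)$ runs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schatten}]
It suffices to estimate $\Psi$ to additive error $O(\epsilon)$ at each node of Lemma \ref{lem:quad}. The total error is then $O(\epsilon L)$, and we rescale $\epsilon$ by a factor $O(L)$.

For the second runtime, use Lemma \ref{lem:node} at every node. For all $z\ge1$,
\[
\min\{z,1/\epsilon\}^{1/p}\Big(1+\frac1{\epsilon^2z}\Big)\le\epsilon^{-1/p}+\epsilon^{-2}\min\{z,1/\epsilon\}^{1/p-1}\le2\epsilon^{-\max\{2,\,1+1/p\}}.
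\]

For the first runtime, use Lemma \ref{lem:node} only at the nodes with $\lambda^p\le\epsilon^2$. Each of these costs $\tilde O(m\Gamma_p\epsilon^{-1/p})$. For the other nodes let $k=\lceil\epsilon^{-3}\rceil$. Since $\sigma_k^p\le1/k$, the terms of $\Psi(\lambda)$ with $i>k$ sum to at most
\[
\lambda^{-p}\sum_{i>k}\sigma_i^{2p}\le\epsilon^{-2}\sigma_k^p\le\epsilon.
\]
Each remaining term $\lambda^p(\sigma_i^2/(\sigma_i^2+\lambda^2))^\ell$ is Lipschitz in $\sigma_i^2$, with constant $\ell\lambda^{p-2}\le\ell\epsilon^{-1-4/p}$. We call Lemma \ref{lem:top} once with $\delta=\epsilon^{5+4/p}$, and round negative estimates up to zero. This determines $\Psi$ to error $O(\epsilon)$ at all these nodes, in $\tilde O(m+\poly(1/\epsilon))$ time.
\end{proof}

\end{document}
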